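\documentclass[11pt,a4paper]{amsart}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\renewcommand{\H}{\mathbb H}
\renewcommand{\P}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newcommand{\Lip}{\operatorname{Lip}(\kappa,\delta)}
\newcommand{\SLE}{\ensuremath{\operatorname{SLE}_{16/3}}}

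\title[FK-Ising model on all s-embeddings approximating a maximal surface]{Conformal Invariance of the FK-Ising Model on All S-Embeddings Approximating a Maximal Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that FK-Ising interfaces converge to \SLE\ on every sequence of proper s-embeddings which converges to a maximal surface in the Minkowski space $\R^{2,1}$. Nothing is assumed about the angles, the edge lengths, or the rate at which the surface is approached. This extends a theorem of Park, which requires uniformly bounded geometry and an error of the order of the mesh size. Among smooth space-like limits, maximality is also necessary. The proof rests on an interior estimate and a boundary estimate for s-holomorphic functions, both valid under $\Lip$ alone. The first removes the assumption Exp-Fat from the regularity theory on s-embeddings.
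\end{abstract}

\maketitle

\section{Introduction}
The planar Ising model is one of the few lattice models whose conformal invariance has been proved. Smirnov \cite{smirnov-icm,smirnov} showed that a fermionic observable of its Fortuin-Kasteleyn (FK) representation on $\mathbb Z^2$ has a holomorphic scaling limit. This identifies the limit of the interface as the Schramm-Loewner Evolution \SLE\ \cite{cdhks,ks}. The same holds on isoradial graphs with angles bounded from below \cite{cs}.

To treat general weighted planar graphs, Chelkak \cite{chelkak} introduced \emph{s-embeddings}. These are tilings by tangential quadrilaterals, and they lift to discrete surfaces in $\R^{2,1}$. In the picture proposed in \cite[Section 2.7]{chelkak}, the limit of these surfaces carries the conformal structure of the model, and its mean curvature is the mass. One therefore expects \SLE\ whenever the limit is \emph{maximal}, i.e.\ space-like with zero mean curvature.

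This was proved for flat limits by Chelkak \cite{chelkak}, and for maximal limits with bounded second derivatives by Park \cite{park}. Both assume that all edge lengths are comparable to $\delta$, that all angles are bounded from below, and that the discrete surface is within $O(\delta)$ of its limit. These assumptions provide polynomially small errors, which are used to control the observable near a rough boundary. Convergence results for the observable in smooth domains were obtained in \cite[Chapter 6]{mahfouf-phd}, but domains slit by an interface are not smooth. In other directions, the preprints \cite{oa-disorder,oa-thermal} treat weak independent bond disorder and the massive model on isoradial graphs.

Part of the theory is available under two weaker assumptions. The first, $\Lip$, says that the discrete surface is uniformly space-like above the scale $\delta$. The second, Exp-Fat, forbids long chains of tiles with exponentially small inradius. Together they give precompactness of observables \cite{clr,chelkak}, crossing estimates \cite{mahfouf} and convergence of full-plane fermions \cite{mahfouf-qc}. Whether Exp-Fat is needed was open even for crossing estimates \cite[Remark 1.1]{cw}. For harmonic functions on Tutte embeddings, it is assumed for the convergence of gradients, though not for that of the functions \cite{bclr}.

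We show that convergence of the surfaces is enough by itself. Instead of discretising the Laplace-Beltrami operator, we construct exact s-holomorphic test functions which stay bounded however degenerate the tiles are, and compare the observable with them. The comparison uses only signs and planar topology, so the size of the discretisation error plays no role. On the other hand, it gives no rate of convergence.

\subsection{FK-Ising model on s-embeddings}
A \emph{proper s-embedding} $\cS$ is a locally finite edge-to-edge tiling of a planar region by non-degenerate tangential quadrilaterals, called \emph{quads}, whose vertices are alternately black and white. Quads need not be convex. Their sides $c=(v^\bullet v^\circ)$ are called \emph{corners}. A quad $e=(v_0^\bullet v_0^\circ v_1^\bullet v_1^\circ)$ carries a black edge $v_0^\bullet v_1^\bullet$ and a white edge $v_0^\circ v_1^\circ$, both drawn through the centre of its circle. If $\varphi^\bullet_j,\varphi^\circ_j$ are its half-angles, define $\theta_e\in(0,\frac\pi2)$ and $x_e$ by
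\[
\tan^2\theta_e=\frac{\sin\varphi_0^\bullet\sin\varphi_1^\bullet}{\sin\varphi_0^\circ\sin\varphi_1^\circ},\qquad x_e=\tan\frac{\theta_e}2 .
\]
In the \emph{FK-Ising model}, a set $\mathsf P$ of open black edges has probability proportional to
\[
2^{\#\operatorname{clusters}(\mathsf P)}\prod_{e\in\mathsf P}\frac{2x_e}{1-x_e},
\]
and a white edge is open when the black edge crossing it is not.

The centre of a quad splits it into four triangles. Let $\cQ$ be the continuous function, defined up to a constant, whose gradient on the triangle with side $(v^\bullet v^\circ)$ is $(v^\bullet-v^\circ)/|v^\bullet-v^\circ|$. Its graph is the discrete surface in $\R^{2,1}$. Exchanging the colours gives the dual model and replaces $\cQ$ by $-\cQ$. For $\kappa<1$ and an open set $U$ covered by $\cS$, we consider the condition
\begin{enumerate}
\item[$\Lip$:] $|\cQ(p)-\cQ(q)|\le\kappa|p-q|$ for every segment $[p,q]\subset U$ of length at least $\delta$.
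\end{enumerate}
It forces quads away from $\partial U$ to have diameter at most $2\delta$, but they may be arbitrarily small and thin.

A \emph{Dobrushin domain} $(\Omega^\delta,a^\delta,b^\delta)$ is a bounded simply connected domain whose boundary is traced counter-clockwise by a corner $a^\delta$, a path of white edges, a corner $b^\delta$ and a path of black edges. The two paths are the \emph{white arc} and the \emph{black arc}, and their edges are declared open. The domain is tiled by quads and by half-quads based on the two arcs; we call these \emph{cells}. The \emph{interface} $\gamma^\delta$ is the simple curve from $a^\delta$ to $b^\delta$ separating the cluster of the black arc from that of the white arc.

We work with a sequence $\delta\downarrow0$ in the following setting.
\begin{enumerate}
\item[(A1)] The proper s-embeddings $\cS^\delta$ cover $U$ and satisfy $\Lip$ there, with $\kappa<1$ fixed.
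\item[(A2)] The Dobrushin domains $(\Omega^\delta,a^\delta,b^\delta)$ lie in a fixed compact subset of $U$ and converge to $(\Omega,a,b)$ in the Carath\'eodory sense.
\item[(A3)] The functions $\cQ^\delta$ converge locally uniformly on $\Omega$ to a smooth function $\vartheta$.
\end{enumerate}
We write $\Sigma$ for the graph of $\vartheta$ with the metric $|dz|^2-d\vartheta^2$. The mode of convergence in our main result is specified in Section \ref{subsec:framework}.

\begin{thm}\label{thm:main}
Assume \textup{(A1)--(A3)}. If $\vartheta$ is maximal, then $\gamma^\delta$ converges in law to \SLE\ on $\Sigma$ from $a$ to $b$.
\end{thm}

Bounded geometry implies (A1), with $\delta$ multiplied by a constant, so this extends \cite[Theorem 1.1]{park}. Moreover, (A1) serves only to control the embeddings near $\partial\Omega$. It can be dropped when the surfaces converge there too.

\begin{corollary}\label{cor:main}
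Let $\cS^n$ be any proper s-embeddings covering $U$ such that $\cQ^n$ converges locally uniformly on $U$ to a maximal $\vartheta$. Then the interfaces in any Dobrushin domains as in \textup{(A2)} converge to \SLE\ on $\Sigma$.
\end{corollary}
\begin{proof}
After shrinking $U$, we have $|\nabla\vartheta|\le\kappa'<1$ and $\epsilon_n:=\sup_U|\cQ^n-\vartheta|\to0$. Then (A1) holds with $\kappa=(1+\kappa')/2$ and $\delta=4\epsilon_n/(1-\kappa')$.
\end{proof}

The case $\vartheta=0$ already includes all isoradial graphs, with no condition on the angles, and all the circle patterns of \cite{lis} whose largest radius tends to $0$. We also confirm the expectation, stated in \cite{park}, that maximality cannot be dropped.

\begin{thm}\label{thm:converse}
Assume \textup{(A1)} and \textup{(A3)}. If $\vartheta$ is not maximal, there is a marked domain $D\Subset\Omega$ such that, whichever Dobrushin domains approximate it, the interfaces do not converge to \SLE\ on $\Sigma$ in $D$.
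\end{thm}

\subsection{SLE convergence framework}\label{subsec:framework}
Extend the Beltrami coefficient of $\Sigma$ by zero outside $\Omega$, and let $\zeta:\C\to\C$ be a quasiconformal homeomorphism with this coefficient. It is a smooth isothermal coordinate on $\Sigma$, and `conformal' will always refer to $\zeta$. Assumption (A2) provides conformal maps $\psi_\delta:\Omega^\delta\to\H$ and $\psi:\Omega\to\H$, sending the marked points to $0$ and $\infty$, such that $\psi_\delta^{-1}\to\psi^{-1}$ locally uniformly.

Theorem \ref{thm:main} states that $\psi_\delta(\gamma^\delta)$ converges in law to chordal \SLE, uniformly up to reparametrisation in the spherical metric. In particular, the curves $\gamma^\delta$ converge uniformly in the plane if $\psi_\delta^{-1}\to\psi^{-1}$ uniformly.

We now define the martingale observable. A \emph{lift} of a corner $c$ is a choice of the square root $\cX(c)=(v^\bullet-v^\circ)^{1/2}$. Lifts of two consecutive sides of a quad are \emph{adjacent} if one root is continued to the other by rotating through the quad. Fix a lift of $b^\delta$. The sequence of corners crossed by $\gamma^\delta$ then has a unique lift $\tilde\gamma^\delta$ made of adjacent lifts. For a lifted corner $c$ with opposite lift $c^*$, Smirnov's observable is
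\[
X^\delta(c)=\P[c\in\tilde\gamma^\delta]-\P[c^*\in\tilde\gamma^\delta].
\]
For each quad $e\subset\Omega^\delta$ there is a unique $F^\delta(e)\in\C$ such that $X^\delta=\Re(F^\delta(e)\cX)$ on its sides. We regard $F^\delta$ as a piecewise constant function. Define $\alpha,\beta$ on $\Omega$ by $\partial_\zeta z=\alpha^2$ and $\partial_\zeta\vartheta=\alpha\beta$, and put $\Phi=\frac1\pi\log\psi$.

\begin{thm}\label{thm:observable}
Under the assumptions of Theorem \ref{thm:main}, and up to a global sign,
\[
F^\delta\longrightarrow\frac{\bar\alpha\phi-\beta\bar\phi}{|\alpha|^2-|\beta|^2},\qquad\text{where }\phi=(-2i\,\partial_\zeta\Phi)^{1/2},
\]
uniformly on compact subsets of $\Omega$.
\end{thm}

The usual passage from observables to curves \cite{ks} needs crossing estimates at all scales, whereas we have no information below the scale $\delta$. We use a criterion of Sheffield and Sun \cite{ss} instead.

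\subsection{Outline of the paper}
Section \ref{subsec:continuum} describes the continuum equation. In Section \ref{subsec:discrete} we state the two main estimates, Propositions \ref{prop:gradient} and \ref{prop:beurling}, and deduce Theorem \ref{thm:observable}. We construct the test functions in Section \ref{subsec:test} and prove the estimates in Sections \ref{subsec:gradient} and \ref{subsec:beurling}. Section \ref{sec:interface} proves Theorems \ref{thm:main} and \ref{thm:converse}. Unless other data have been fixed, constants depend only on $\kappa$.

\section{Convergence of the Martingale Observable}

\subsection{Lorentz geometry and the continuum equation}\label{subsec:continuum}
We recall, in our normalisation, a computation from \cite[Section 2.7]{chelkak}. Derivatives here are taken in $\zeta$. Since $\zeta$ is isothermal and preserves orientation, we have $|\beta|<|\alpha|$ and
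\[
dz=\alpha^2d\zeta+\bar\beta^2d\bar\zeta,\qquad d\vartheta=\alpha\beta\,d\zeta+\bar\alpha\bar\beta\,d\bar\zeta .
\]
Define $m$ by $\bar\partial\beta=m\bar\alpha$. As $dz$ is closed, $\bar\partial\alpha=\bar m\bar\beta$. As $\partial\bar\partial\vartheta=m|\alpha|^2+\bar m|\beta|^2$ is real, so is $m$. Thus $\partial\bar\partial(z,\vartheta)=m\,(2\alpha\bar\beta,|\alpha|^2+|\beta|^2)$, and $\Sigma$ is maximal if and only if $m\equiv0$.

Let $f$ be continuous and put $\phi=\alpha f+\beta\bar f$, so that $f\,dz+\bar f\,d\vartheta=\alpha\phi\,d\zeta+\bar\beta\bar\phi\,d\bar\zeta$. If this form is closed, the distribution $\Lambda=\bar\partial\phi-m\bar\phi$ satisfies $\alpha\Lambda=\bar\beta\bar\Lambda$, and hence vanishes. Then $\phi$ is smooth, and
\begin{equation}\label{eq:continuum}
h:=\tfrac12\int\Re(f^2dz+|f|^2d\vartheta)=\tfrac12\int\Re(\phi^2d\zeta)
\quad\text{satisfies}\quad |\nabla h|=\tfrac12|\phi|^2,\quad\Delta h=4m|\nabla h|.
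\end{equation}

\subsection{Estimates for the discrete observable}\label{subsec:discrete}
We first recall some facts from \cite[Sections 1.2 and 2]{chelkak}, which go back to \cite{smirnov,cs}. A \emph{spinor} is a real function $X$ on lifted corners with $X(c^*)=-X(c)$. Write $c_{pq}=(v_p^\bullet v_q^\circ)$ for the sides of a quad $e$. The \emph{propagation equation} on $e$ is
\begin{equation}\label{eq:propagation}
X(c_{pq})=X(c_{p,1-q})\cos\theta_e+X(c_{1-p,q})\sin\theta_e
\end{equation}
for adjacent lifts. It holds if and only if $X=\Re(F_X(e)\cX)$ on the sides of $e$ for some $F_X(e)\in\C$. Such functions $F_X$ are called \emph{s-holomorphic}. They form a real vector space containing all complex constants. Given two of them, the formula
\begin{equation}\label{eq:primitive}
dH[X,Y]=\tfrac12\Re(F_XF_Y\,dz+F_X\overline{F_Y}\,d\cQ)
\end{equation}
locally defines a continuous function, whose increment from $v^\circ$ to $v^\bullet$ along a corner $c$ is $X(c)Y(c)$. We write $H_X=H[X,X]$. Note that $|\nabla H_X|\le|F_X|^2$. On a quad, $H_X$ is monotone in the direction $\overline{F_X}{}^2$, so its extreme values are attained at vertices.

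The observable $X^\delta$ has the following properties. They hold for any angles $\theta_e\in(0,\frac\pi2)$, whether or not these come from the embedding.
\begin{enumerate}
\item[(O1)] It satisfies \eqref{eq:propagation} on every quad of $\Omega^\delta$. It takes equal values on adjacent lifts of the two corners of a half-quad.
\item[(O2)] The function $H^\delta$ on vertices with increments $(X^\delta)^2$ can be normalised to be $0$ on the white arc and $1$ on the black arc, and then $0\le H^\delta\le1$. If $u$ is the black vertex of a half-quad based on the white arc, then $H^\delta(u)=\P[u\leftrightarrow\text{black arc}]^2$.
\item[(O3)] Conditionally on the first $k$ steps of $\gamma^\delta$, the remainder is the interface of a smaller Dobrushin domain $\Omega_k^\delta$. The observables of these domains at a given corner form a martingale as long as the corner stays in $\Omega_k^\delta$.
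\end{enumerate}

We take one result from the existing regularity theory. It does not require Exp-Fat.

\begin{proposition}[{\cite[Proposition 6.13]{clr}, \cite[(2.23)]{chelkak}}]\label{prop:holder}
There are $C,\eta_0>0$ such that, if $\Lip$ holds on $B(p,R)$ and $F$ is s-holomorphic there, then $\osc_{B(p,r)}F\le C(r/R)^{\eta_0}\osc_{B(p,R)}F$ for $C\delta\le r\le R$.
\end{proposition}

Hence bounded s-holomorphic functions have locally uniform subsequential limits as $\delta\to0$. Uniform convergence of $\cQ^\delta$ implies weak-$*$ convergence of $\nabla\cQ^\delta$ in $L^\infty$, so \eqref{eq:primitive} passes to such limits with $\vartheta$ in place of $\cQ$. Taking $F_Y$ constant shows that $f\,dz+\bar f\,d\vartheta$ is closed for every limit $f$.

In \cite{chelkak} it is shown that either $F_X$ is controlled by $H_X$, or it is exponentially large in $1/\delta$; Exp-Fat is assumed in order to exclude the second case. Our first estimate says that the first case always holds.

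\begin{proposition}\label{prop:gradient}
There is $C$ such that, if $\Lip$ holds on $B(p,r)$, $r\ge C\delta$, and $F_X$ is s-holomorphic there, then for any quad $e\ni p$,
\[
|F_X(e)|^2\le Cr^{-1}\osc_{B(p,r)}H_X .
\]
\end{proposition}

For the second estimate, we allow the angles $\theta_e$ to be modified on some set of quads, and write $H$ for the function in (O2). Call a vertex \emph{good} if it lies in the open set $\Omega^\delta$ and belongs neither to a modified quad nor to a half-quad based on the black arc. A \emph{good path} is a sequence of vertices, all good except possibly the last, in which consecutive vertices belong to a common cell. We draw it as a curve through these cells.

\begin{proposition}\label{prop:beurling}
There are $C,\eta>0$ with the following property. Let $p\notin\Omega^\delta$ and $r\ge C\delta$, and assume $\Lip$ on $B(p,2R)$. Let $v$ be a vertex of $\Omega^\delta$ in the annulus $A=\{r\le|z-p|\le R\}$. Suppose that every good path from $v$ inside $A$ ends at a good vertex or on the white arc. Then
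\[
H(v)\le C\max\Big\{\frac r{|v-p|},\frac{|v-p|}R\Big\}^{\eta}.
\]
The same holds for $1-H$ with the colours exchanged.
\end{proposition}

We will often use the following consequence of the classical Beurling estimate.
\begin{enumerate}
\item[(B)] Let $G$ map a subdomain of a fixed bounded set conformally onto $\D$, with $G^{-1}(0)$ at distance at least $d$ from the boundary. Then $G$ maps curves of diameter $r$ to curves of diameter $o(1)$ as $r\to0$, uniformly for fixed $d$.
\end{enumerate}

\begin{lemma}\label{lem:limits}
Under \textup{(A1)--(A3)}, the pairs $(F^\delta,H^\delta)$ are precompact for locally uniform convergence on $\Omega$. Every limit $(f,h)$ satisfies \eqref{eq:continuum}, and $h\circ\psi^{-1}$ tends to $0$ on $(0,\infty)$ and to $1$ on $(-\infty,0)$.
\end{lemma}
\begin{proof}
By (O2) and Proposition \ref{prop:gradient}, the $F^\delta$ are locally bounded. This gives everything except the boundary values. Fix $t>0$. By (B), there is $R>0$ such that, if $\psi(z)$ is close enough to $t$ and $\delta$ is small, no curve in $\Omega^\delta$ of diameter at most $3R$ joins $z$ to the black arc. Apply Proposition \ref{prop:beurling} with $r=C\delta$, a vertex $v$ next to $z$, and the point $p\in\partial\Omega^\delta$ nearest to $v$. In the limit we obtain $h(z)\le C(\dist(z,\partial\Omega)/R)^\eta$, which tends to $0$ as $\psi(z)\to t$. The black arc is treated by exchanging the colours.
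\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:observable}]
When $m\equiv0$, every limit $h$ is a bounded harmonic function with the boundary values of $\Im\Phi$. So $h=\Im\Phi$, and \eqref{eq:continuum} gives $\phi^2=-2i\,\partial_\zeta\Phi$. It remains to solve $\phi=\alpha f+\beta\bar f$ for $f$.
\end{proof}

\subsection{Construction of test functions}\label{subsec:test}
Suppose that $\Lip$ holds on $B(0,R)$ and that $\cQ(0)=0$. We use the coordinates
\[
T=x+iy:=\tfrac12(z+\cQ(z)),
\]
in which the tiling becomes an \emph{S-graph} in the sense of \cite{chelkak}. The map $T$ is $1$-Lipschitz, and $|T(p)-T(q)|\ge\frac{1-\kappa}2|p-q|$ if $|p-q|\ge\delta$. By a degree argument, its image contains $B(0,\frac{1-\kappa}2R)$. Let $\xi=\Re\cX$, so that $F_\xi=1$. By \eqref{eq:primitive},
\begin{equation}\label{eq:perturbation}
H_{\xi+\epsilon Z}=x+2\epsilon H[Z,\xi]+\epsilon^2H_Z,\qquad dH[Z,\xi]=\Re(F_Z\,dT).
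\end{equation}

The next lemma prescribes the boundary values of $H[Z,\xi]$ while keeping $F_Z$ bounded. It is a discrete version of the gradient bound of Rad\'o and von Neumann for saddle surfaces (cf.\ \cite[Chapter 12]{gt}). We derive it from Floater's form of Tutte's theorem \cite{floater}: \emph{a piecewise affine map of a triangulated polygon to the plane is injective, provided that it sends the boundary vertices in order to the vertices of a strictly convex polygon, and sends each interior vertex to a convex combination, with positive weights, of the images of its neighbours.}

\begin{lemma}\label{lem:test}
Let $E$ be an open ellipse and $g$ a smooth function on the plane. There are $R=R(E,\kappa)$ and $L=L(E,g)$ such that the following holds if $\delta$ is small. There are an $L$-Lipschitz function $u$ on $\overline E$, with $u=g+O(L\delta)$ on $\partial E$, and an s-holomorphic function $F_Z$ on the quads $e$ with $T(e)\subset E$, such that
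\[
|F_Z|\le L\quad\text{and}\quad H[Z,\xi]=u\circ T\quad\text{on these quads.}
\]
\end{lemma}
\begin{proof}
The conclusion is preserved under limits, so after a small rotation we may assume that no corner is horizontal. Then $x$ is strictly increasing on horizontal lines. Since $y=\frac12\Im z$, the map $T$ is a homeomorphism onto its image, and it sends each quad to a quadrilateral.

Along a corner, $x(v^\bullet)-x(v^\circ)=\xi(c)^2>0$. So the diagonals of each quadrilateral are separated by a vertical line. It therefore has one reflex vertex, which lies strictly inside the triangle formed by the other three. Also, all sides leaving a given vertex point into an open half-plane, so every vertex is reflex in exactly one quadrilateral.

Add the interior diagonal of each quadrilateral and intersect the resulting graph with $\overline E$, adding a node wherever it meets $\partial E$. Every node in $E$ is a strict convex combination of three neighbours, which lie on the two sides and the diagonal of the quadrilateral where it is reflex. Denote these weights by $\lambda$. In particular, all nodes in $E$ are interior to the convex hull $P$ of the nodes on $\partial E$. Complete the graph to a triangulation of $P$. We can approximate $\lambda$ by weights $\lambda'$ which are positive on all neighbours and still express each interior node as their barycentre. Let $u'$ be the piecewise affine function which equals $g$ at boundary nodes, and equals the $\lambda'$-average of its neighbouring values at interior nodes.

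Choose $L\ge\max_{\overline E}|\nabla g|$ such that, for all $s\in\C$ with $|s|\le1/L$, the map $p\mapsto p-sg(p)$ takes $\partial E$ diffeomorphically to a strictly convex curve. By Floater's theorem, $p\mapsto p-su'(p)$ is injective on $P$ for these $s$. Hence $u'$ is $L$-Lipschitz: if $|u'(p)-u'(q)|>L|p-q|$, then $s=(p-q)/(u'(p)-u'(q))$ contradicts injectivity.

Let $u$ be a subsequential limit as $\lambda'\to\lambda$, extended to an $L$-Lipschitz function on $\overline E$. The boundary nodes are $O(\delta)$-dense in $\partial E$, which gives the boundary condition. If $T(e)\subset E$, the equation at the reflex vertex says that $u$ is affine on $T(e)$, and we put $F_Z(e)=u_x-iu_y$. The increment of $T$ along a corner is $\cX\xi$, so that of $u$ is $\Re(F_Z\cX)\xi$. As $\xi\ne0$, the value $Z=\Re(F_Z\cX)$ is the same from both sides of the corner, and $F_Z$ is s-holomorphic.
\end{proof}

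\begin{lemma}\label{lem:test-limit}
Consider any sequence of embeddings as in Lemma \ref{lem:test} with $\delta\to0$. Along a subsequence, $T$ converges to a bi-Lipschitz map $T_0$, the functions $u$ converge uniformly to a limit $u_0\in C^1(E)$, and $F_Z\to(\partial_xu_0-i\partial_yu_0)\circ T_0$ locally uniformly. Moreover:
\begin{enumerate}
\item[(i)] if $E$ is the unit disc and $g=x^2$, then $u_0(0)\ge c>0$;
\item[(ii)] if $E=\{x^2/\ell^2+y^2/9<1\}$ with $\ell$ small and $g=y^4-y^2$, then for $|y|\le2$,
\[
u_0(0,y)=g(y)+O(\ell^2),\qquad\nabla u_0(0,y)=(0,g'(y))+O(\ell).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Along a subsequence, $\cQ$ converges to some $\kappa$-Lipschitz $\vartheta$, which need not be smooth here. The first assertion follows from Proposition \ref{prop:holder} and \eqref{eq:perturbation}.

Regard $\nu=\frac12(\vartheta-\Re z)$ as a Lipschitz function of $(x,y)$. The limit of \eqref{eq:primitive} for the pair $F_Z$, $-i$ shows that $\partial_xu_0\,dy+\partial_yu_0\,d\nu$ is closed. In other words, $u_0$ is a weak solution for the operator
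\[
\mathcal Lw=\partial_x(w_x+\nu_yw_y)-\partial_y(\nu_xw_y).
\]
This operator is uniformly elliptic, because
\[
dy^2-\nu_y\,dx\,dy-\nu_x\,dx^2=\tfrac14(|dz|^2-d\vartheta^2)\ge\tfrac14(1-\kappa^2)(dx^2+dy^2).
\]
So the weak maximum principle holds. For smooth $w$ the mixed derivatives of $\nu$ cancel, and $\mathcal Lw=w_{xx}+\nu_yw_{xy}-\nu_xw_{yy}$. Thus $x^2+c(1-x^2-y^2)$ is a subsolution for small $c$, which proves (i). In (ii), the barriers $g(y)\pm C(\ell^2-x^2)$ give $|u_0-g|\le C\ell^2$.

Finally, fix $|y|\le2$. Let $w$ be $u_0$ minus the affine function tangent to $g$ at $(0,y)$. Then $w=O(\ell^2)$ on the disc $B\Subset E$ of radius $\ell/2$ about that point. Let $p$ maximise $d(p)|\nabla w(p)|$, where $d=\dist(\cdot,\partial B)$. We have $|\nabla w|\le2|\nabla w(p)|$ on $B(p,d(p)/2)$. In the limit, Proposition \ref{prop:holder} holds at all scales, so $|\nabla w-\nabla w(p)|\le\frac12|\nabla w(p)|$ on $B(p,c\,d(p))$. Integrating along $\nabla w(p)$ gives $d(p)|\nabla w(p)|\le C\osc_Bw\le C\ell^2$. Hence $|\nabla w(0,y)|\le C\ell$.
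\end{proof}

\subsection{Proof of Proposition \ref{prop:gradient}}\label{subsec:gradient}
Suppose that $H_X$ is almost constant although $F_X(e)=1$. For a test function with $F_Y(e)=1$, we will follow a zero of $F_X-tF_Y$ as $t$ increases. It must run to the boundary along a level line of $H_Y$, and $F_X$ is parallel to $F_Y$ along its track. We reach a contradiction by making two tracks cross.

\subsubsection*{Step 1: a continuous extension}
Thicken each vertex to a small closed disc, and each corner to a thin closed band joining two discs. What remains of a quad is a slightly smaller closed tile. We call the discs, bands and tiles \emph{pieces}. There is a continuous map $\pi$, moving points by $O(\delta)$, which sends each piece to the corresponding vertex, corner or quad.

Given an s-holomorphic $F$, let $\hat F=F(e)$ on the tile of $e$, and interpolate linearly across each band. At a vertex $v$, let $w_k\in\partial\D$ be the directions of the corners leaving $v$. The values of $F$ on the sectors between them define a step function on $\partial\D$. Let $P_v$ be its Poisson extension. At $w_k$, the limit of $P_v$ is an affine function of the angle of approach. We therefore replace each $w_k$ by the interval of these angles. We identify the resulting closed disc with the disc of $v$, preserving orientation and matching the intervals with the ends of the bands, and set $\hat F=P_v$ there. Then $\hat F$ is continuous, depends linearly on $F$, and its values are convex combinations of nearby values of $F$.

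Let $J_k$ be the jump of the step function at $w_k$. S-holomorphicity says that $\Re(J_k\cX)=0$ on the corresponding corner. That is, $\bar J_k=\pm w_kJ_k$, with a sign depending only on the colour of $v$. As in the theory of harmonic maps with step boundary values \cite{sheil-small}, and using $\sum J_k=0$, we find with a common constant factor
\[
\partial P_v=\mathrm{const}\sum_k\frac{J_k}{w-w_k},\qquad
\partial\overline{P_v}=\mathrm{const}\sum_k\frac{\pm w_kJ_k}{w-w_k}=\pm w\,\partial P_v .
\]
So the Jacobian of $P_v$ is $(1-|w|^2)|\partial P_v|^2$. Unless $P_v$ is constant, it is positive outside a finite set.

\subsubsection*{Step 2: zeros are stable}
\emph{Let $\mathcal R$ be a closed Jordan region such that $\hat F$ is defined on all pieces meeting it. Let $K$ be a component of $\{\hat F=0\}\cap\mathcal R$ not meeting $\partial\mathcal R$, and let $V$ be a neighbourhood of $K$. Then every continuous function uniformly close enough to $\hat F$ has a zero in $V$.}
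\begin{proof}
Shrink $V$ so that $\overline V\subset\operatorname{int}\mathcal R$ and $\hat F\ne0$ on $\partial V$. It suffices to show that $\deg(\hat F,V,0)>0$.

If $K$ meets a tile or a band, it also meets the adjacent discs. Hence, if $\hat F$ vanished identically on every disc meeting $K$, it would vanish on every piece meeting $K$. Then $K$ would be open, which is impossible. So $K$ meets a disc on which $\hat F$ is not constant, and $\hat F(V)$ contains open sets arbitrarily close to $0$.

The tiles, the bands and the discs where $\hat F$ is constant are mapped into finitely many segments. Choose a regular value in $\hat F(V)$, close to $0$ and off these segments. By Step 1, the Jacobian is positive at all its preimages, so the degree is positive.
\end{proof}

\subsubsection*{Step 3: following a zero}
\emph{Let $F_X,F_Y$ be s-holomorphic near $\mathcal R$, with $\hat F_Y\ne0$ on $\mathcal R$ and $\hat F_X(p_0)=\hat F_Y(p_0)$ for some $p_0\in\mathcal R$. Normalise $\hat H_X=H_X\circ\pi$ and $\hat H_Y=H_Y\circ\pi$ to vanish at $p_0$, and put $\omega=\max_{\mathcal R}|\hat H_X|$. Then there is a continuum in $\mathcal R$, joining $p_0$ to $\partial\mathcal R$, on which}
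\[
\hat F_X/\hat F_Y\in[1,\infty)\qquad\text{and}\qquad|\hat H_Y|\le\omega .
\]
\begin{proof}
Consider the compact set
\[
\mathcal A=\big\{(p,t)\in\mathcal R\times[1,\infty):\ \hat F_X(p)=t\hat F_Y(p),\ \ |\hat H_Y(p)-t^{-2}\hat H_X(p)|\le\omega(1-t^{-2})\big\}.
\]
It contains $(p_0,1)$, and $|\hat H_Y|\le\omega$ on it. It suffices to show that the component of $(p_0,1)$ meets $\partial\mathcal R\times[1,\infty)$. If it does not, it lies in a relatively open and closed set $\mathcal A'\subset\mathcal A$ which does not either. Take $(p,t)\in\mathcal A'$ with $t$ maximal, and let $K$ be the component of $p$ in the zero set of $\hat F_{X-tY}$ in $\mathcal R$.

The function $\hat H_X-t^2\hat H_Y=H[X-tY,X+tY]\circ\pi$ is constant on every piece containing a zero of $\hat F_{X-tY}$. This is clear for discs and tiles. On the band of a corner $c$ we have $\Re(\hat F_{X-tY}\cX(c))=(X-tY)(c)$, so a zero there forces $(X-tY)(c)=0$. Consequently $\hat H_Y-t^{-2}\hat H_X$ is constant on a neighbourhood of $K$.

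In particular, $K\times\{t\}$ lies in $\mathcal A$, hence in $\mathcal A'$, and so $K$ does not meet $\partial\mathcal R$. By Step 2, there are solutions $(p',t')$ of $\hat F_X=t'\hat F_Y$ with $t'>t$, arbitrarily close to $K\times\{t\}$. They satisfy
\[
|\hat H_Y(p')-t'^{-2}\hat H_X(p')|\le\omega(1-t^{-2})+\omega(t^{-2}-t'^{-2})=\omega(1-t'^{-2}).
\]
So they lie in $\mathcal A$, and eventually in $\mathcal A'$. This contradicts the maximality of $t$.
\end{proof}

\subsubsection*{Step 4: two tracks cross}
Fix a small $\ell$, and let $E,g$ be as in Lemma \ref{lem:test-limit}(ii). Suppose that the proposition fails. After translating, rescaling, rotating and multiplying $X$ by a constant, we obtain a sequence of embeddings with $\delta\to0$ on the disc $B(0,R)$ of Lemma \ref{lem:test}, such that
\[
F_X(e)=1\ \text{ for a quad }e\ni0,\qquad\osc_{B(0,R)}H_X\to0.
\]
Take $F_Z$ from Lemma \ref{lem:test}, and subtract a constant so that $F_Z(e)=0$. Along a subsequence, $H[Z,\xi]\to u\circ T_0$, where $u$ is $u_0$ minus its tangent affine function at $0$. By Lemma \ref{lem:test-limit}(ii), for small $\ell$,
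\begin{equation}\label{eq:shape}
u(0,\pm0.9)<-0.1,\qquad u(0,\pm1.1)>0.1,\qquad|u_y(0,y)|\ge1\ \text{ for }0.9\le|y|\le1.1 .
\end{equation}

Let $\mathcal R=T_0^{-1}([-\ell/2,\ell/2]\times[-2,2])$, with coordinates $x+iy=T_0$. Fix $\epsilon>0$, small in terms of $\ell$ and $u$, and then take $\delta$ small. For $j\in\{-1,0,1\}$, apply Step 3 to $Y_j=\xi+j\epsilon Z$ with $p_0$ in the tile of $e$. We obtain continua $\Gamma_j$. The function $u$ is Lipschitz and $H_Z$ is bounded on $\mathcal R$, so \eqref{eq:perturbation} gives
\begin{equation}\label{eq:track}
x=-2j\epsilon\,u(0,y)+O(\epsilon^2)\qquad\text{on }\Gamma_j.
\end{equation}
Thus each $\Gamma_j$ reaches the top or the bottom of $\mathcal R$. Two of them, $\Gamma_j$ and $\Gamma_k$, reach the same side, say the top.

Both contain subcontinua crossing the strip $0.9\le y\le1.1$. By \eqref{eq:shape} and \eqref{eq:track}, their left-to-right order is opposite on the two sides of the strip, so they meet at a point $q$ in it. At $q$, both $1+j\epsilon\hat F_Z$ and $1+k\epsilon\hat F_Z$ are positive multiples of $\hat F_X$. Since $j\ne k$, this forces $\Im\hat F_Z(q)=0$. But $\Im\hat F_Z(q)=-u_y(q)+o(1)$, which is bounded away from $0$ by \eqref{eq:shape} and the continuity of $u_y$. This contradiction proves Proposition \ref{prop:gradient}.\qed

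\subsection{Proof of Proposition \ref{prop:beurling}}\label{subsec:beurling}
Let $X$ be the observable, so that $H=H_X$ on vertices. We begin with a form of the comparison principle \cite[Proposition 2.11]{chelkak}, which is due to Park. We need it to hold next to the white arc, so we include the proof.

\subsubsection*{Step 1: comparison}
\emph{Let $V$ be a set of good vertices, and let $F_Y$ be s-holomorphic, with a primitive $H_Y$, on all quads of $\cS$ touching $V$. From any vertex of $V$ there is a good path, stopped on leaving $V$, along which $H-H_Y$ is non-decreasing.}
\begin{proof}
Adding a small constant to $F_Y$ and passing to the limit, we may assume that $X^2\ne Y^2$ on all corners involved. It then suffices to find, for each $v\in V$, a vertex in a common cell where $H-H_Y$ is strictly larger.

Let $v$ be black. If $X^2<Y^2$ on some corner at $v$, take the white end of that corner. Otherwise $|X|>|Y|$ on all corners at $v$. Following adjacent lifts once round $v$ reverses the sign of $X$. By (O1), the sign does not change across a half-quad. So there is a whole quad, with $v=v_0^\bullet$, on which $X(c_{00})X(c_{01})<0$. Both $X+Y$ and $X-Y$ have the signs of $X$ on these two corners. By \eqref{eq:propagation}, each of them has the same sign on $c_{10}$ as on $c_{00}$, and a larger modulus. Hence
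\[
(H-H_Y)(v_1^\bullet)-(H-H_Y)(v_0^\bullet)=(X^2-Y^2)(c_{10})-(X^2-Y^2)(c_{00})>0.
\]
A good white vertex is surrounded by whole quads, and the same argument applies there with $X$ and $Y$ exchanged.
\end{proof}

\subsubsection*{Step 2: moving in a prescribed direction}
\emph{Put $C_0=4/(1-\kappa)$. Let $s\ge C\delta$, assume $\Lip$ on $B(q,2C_0s)$, and let $v$ be a vertex with $|v-q|\le s$. Suppose that $H\le M$ along all good paths from $v$ in $B(q,C_0s)$. Then one of these paths ends at a vertex $v'$ such that
\[
M-H(v')\le C\,(M-H(v)),
\]
and either $v'$ is not good or $|v'-q|\le s/2$.}
\begin{proof}
We use a Hopf barrier whose level sets are light cones. Assume that $q=0$, $s=1$ and $\cQ(0)=0$. Put $G=M-H$; by a limiting argument we may assume $G(v)>0$. Let $\rho(z)=|z|+\cQ(z)\ge0$, and for a large $\lambda$ define
\[
\Psi=K(e^{-\lambda\rho}-e^{-3\lambda}),\qquad K=G(v)/(e^{-2\lambda}-e^{-3\lambda}).
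\]
Then $G(v)\le\Psi(v)$ and $\Psi\le K$.

Suppose that we have reached a good vertex $w$ with $|w|>\frac12$ and $G(w)\le\Psi(w)$. Since $G(w)\ge0$, we have $\rho(w)\le3$, and so $|w|\le3/(1-\kappa)$. We claim that there is a good path of diameter less than $1$ from $w$ to a vertex $w'$ such that one of the following holds:
\begin{enumerate}
\item[(a)] $w'$ is not good and $G(w')\le CK$;
\item[(b)] $(G-\Psi)(w')<(G-\Psi)(w)$.
\end{enumerate}
There are finitely many vertices, so iterating the claim proves the statement.

Rotate the plane so that $w>0$, and put $x+iy=T-T(w)$. Take $\sigma$ with $\delta\ll\sigma\ll1/\lambda$. On the disc $|x+iy|\le\sigma$ we have $\rho-\rho(w)=2x+O(\sigma^2)$. With $k=Ke^{-\lambda\rho(w)}$, this gives
\begin{equation}\label{eq:barrier}
\Psi-\Psi(w)=k\big(-2\lambda x+2\lambda^2x^2+O(\lambda\sigma^2+\lambda^3\sigma^3)\big).
\end{equation}
Rescaling Lemmas \ref{lem:test} and \ref{lem:test-limit}(i), we find on this disc a bounded $F_Z$ for which $u=H[Z,\xi]$ satisfies $u(w)\ge c\sigma$, and $u=x^2/\sigma+O(\delta)$ within $O(\delta)$ of the circle. Let $V$ be the set of good vertices with $|x+iy|\le\sigma-C\delta$. If we normalise $H_Z(w)=0$, then $H_Z=O(\sigma)$ on the quads touching $V$.

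Put $Y=(2k\lambda)^{1/2}(\xi-\frac12\lambda\sigma Z)$. By \eqref{eq:perturbation},
\[
-H_Y=k\big(-2\lambda x+2\lambda^2\sigma(u-u(w))+O(\lambda^3\sigma^3)\big),\qquad H_Y(w)=0.
\]
Step 1 gives a path of diameter $O(\sigma)$ from $w$ to a vertex $w'\notin V$ with $G(w')\le G(w)-H_Y(w')$. If $w'$ is not good, (a) follows. Otherwise $w'$ is within $O(\delta)$ of the circle, and \eqref{eq:barrier} yields
\[
(G-\Psi)(w')-(G-\Psi)(w)\le k\lambda^2\sigma^2\big(-2c+O(\lambda^{-1}+\lambda\sigma+\delta/\sigma)\big).
\]
This is negative if we choose $\lambda$ large, then $\sigma$ small, and then $\delta$ small, all in terms of $\kappa$.
\end{proof}

\subsubsection*{Step 3: iteration over scales}
Let $A_j=\{2^{-j}\le|z-p|/|v-p|\le2^j\}$, and let $M_j$ be the maximum of $H$ along good paths from $v$ in $A_j$. Since $H(v)\le M_0$ and $M_j\le1$, it suffices to prove that $M_j\le(1-c)M_{j+1}$ whenever $A_{j+1}\subset A$.

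Let $M_j$ be attained at $w$. If $w$ is not good, it lies on the white arc and $M_j=0$. Otherwise put $d=|w-p|$. Draw a curve of fixed shape, within $d/4$ of the circle $|z-p|=d$, which starts at $w$, goes round $p$ and then crosses itself transversally. Apply Step 2 repeatedly, with $M=M_{j+1}$, with $s$ a small fixed multiple of $d$, and with points $q$ spaced $s/2$ apart along the curve.

If we never met a vertex that is not good, the resulting path would contain a loop in $\Omega^\delta$ surrounding $p$. This is impossible, since $\Omega^\delta$ is simply connected. So after a bounded number of applications we arrive on the white arc, where $H=0$. Therefore $M_{j+1}\le C(M_{j+1}-M_j)$, which proves Proposition \ref{prop:beurling}.\qed

\section{Convergence of the Interface}\label{sec:interface}

\subsection{A crossing estimate}
The estimates of \cite{mahfouf} assume Exp-Fat, so we derive the one we need from Proposition \ref{prop:beurling}.

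\begin{proposition}\label{prop:crossing}
Assume \textup{(A1)}. Let $\chi,\chi'$ be disjoint crosscuts of $\Omega^\delta$ which avoid the vertices and have their endpoints on the white arc, and let $\chi$ separate $\chi'$ from the black arc. Suppose that $\diam\chi\le r$ and that every curve in $\Omega^\delta$ from $\chi$ to $\chi'$ has diameter at least $R$, where $C\delta\le r\le R\le\dist(\Omega^\delta,\partial U)$. Then
\[
\P[\gamma^\delta\cap\chi'\ne\varnothing]\le C(r/R)^{\eta/4}.
\]
The same holds with the colours exchanged.
\end{proposition}
\begin{proof}
We may assume that $R/r$ is large. Let $u$ be the black vertex of a half-quad in which $\chi'$ ends. Modify the angles of all quads meeting $\chi'$ to be close to $\frac\pi2$, and write $\P'$, $X$, $H$ for the modified measure, observable and primitive. As these angles tend to $\frac\pi2$, the black vertices of all cells meeting $\chi'$ become connected to $u$. If $\gamma^\delta$ meets $\chi'$, one of these vertices is connected to the black arc. By monotonicity in the weights, it therefore suffices to bound $\P'[u\leftrightarrow\text{black arc}]=H(u)^{1/2}$ uniformly in the modification.

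Suppose that $X$ does not vanish identically around an interior black vertex $v_0^\bullet$. As in Step 1 of Section \ref{subsec:beurling}, some quad at this vertex has $X(c_{00})\ne0$ and $X(c_{00})X(c_{01})\le0$, after labelling its white vertices suitably. Equation \eqref{eq:propagation}, with the modified angle, gives $|X(c_{10})|>|X(c_{00})|$. So $H(v_1^\bullet)>H(v_0^\bullet)$, and we can repeat the argument at $v_1^\bullet$. Thus, if $H(u)>0$, there is a path from $u$ to the black arc along which $H\ge H(u)$.

Let $p$ be an endpoint of $\chi$. Follow this path backwards from its first crossing of $\chi$, until the first vertex $v$ with $|v-p|\ge\sqrt{rR}$. Good paths from $v$ in $\{2r\le|z-p|\le R/4\}$ do not cross $\chi$, so they reach no cell touching the black arc. By the definition of $R$, they reach no cell meeting $\chi'$ either. Proposition \ref{prop:beurling} gives $H(u)\le H(v)\le C(r/R)^{\eta/2}$.
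\end{proof}

\begin{remark}
Let $\Omega^\delta$ approximate a rectangle with sides at least $C\delta$ whose bottom is the black arc, and let $\chi'$ run along its top. The path in this proof has a vertex $v$ at mid-height. Applying Step 2 of Section \ref{subsec:beurling} along a horizontal segment from $v$, we reach the white arc and find $1\le C(1-H(u))$, where $C$ depends on $\kappa$ and the aspect ratio. So, with alternating boundary conditions, the crossing probability is bounded away from $1$, and by duality from $0$. This is the rectangle estimate of \cite{mahfouf} without Exp-Fat; compare \cite[Remarks 1.1 and 1.2]{cw}.
\end{remark}

\subsection{Proof of Theorem \ref{thm:main}}
For $w\in\H$, a chordal curve avoiding $w$ has a finite total capacity seen from $w$, and a radial Loewner driving function up to that capacity. We call this pair its \emph{radial data} at $w$. Driving functions are extended by their final values and compared uniformly. We use \cite[Corollary 1.6]{ss}: \emph{consider random simple chordal curves in $\H$ which meet the boundary only at their endpoints. Suppose that, at each point of a countable dense set, the radial data of the curves and of their reversals converge in law to those of \SLE\ in the respective direction. Then the curves converge in law to \SLE, uniformly up to reparametrisation.}

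Reflecting the plane and exchanging $a^\delta$ with $b^\delta$ preserves our assumptions, so it suffices to treat the forward direction. Let $g_t$ and $W_t$ be the chordal Loewner maps and the driving function of $\psi_\delta(\gamma^\delta)$, and let $t_k$ be the capacity time after $k$ steps. The domain $\Omega_k^\delta$ is obtained from the complement of these steps by removing a collar of width $O(\delta)$ and the regions which it cuts off. By (B), the uniformising maps of the two domains differ by $o(1)$, and we do not distinguish them.

\subsubsection*{Step 1} \emph{$W$ converges in law to $\sqrt{16/3}$ times a Brownian motion, locally uniformly.}
\begin{proof}
We follow the scheme of \cite{lsw,smirnov-icm}. Fix $N$, and stop after the first step during which $t$ or $|W_t|$ reaches $N$. Until then the hulls are bounded, and by (B) both $t$ and $W$ vary by $o(1)$ during each step. Any sequence of such slit marked domains has a Carath\'eodory limit point contained in $\Omega$. So Theorem \ref{thm:observable} holds uniformly over them.

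Fix a large $y$. Evaluate $\alpha F^\delta+\beta\overline{F^\delta}$ for $\Omega^\delta_k$ at $\psi_\delta^{-1}(iy)$, and divide by its value for $k=0$. By (O3), this is a martingale. Up to a uniform $o(1)$, it equals
\[
\sigma_k\Big(\frac{w\,g_t'(w)}{g_t(w)-W_t}\Big)^{1/2}
=\sigma_k\Big(1+\frac{W_t}{2w}+\frac{3W_t^2-16t}{8w^2}+O_N(y^{-3})\Big),\qquad w=iy,\quad t=t_k.
\]
Here the signs $\sigma_k=\pm1$ do not depend on $y$, and $\sigma_0=1$. Optional stopping at the first change of sign shows that such a change has probability $O_N(1/y)+o(1)$. As $y$ is arbitrary, this probability is $o(1)$.

Now take imaginary and real parts, and let $\delta\to0$ and then $y\to\infty$. We find that the increments of $W_t$ and of $W_t^2-\frac{16}3t$ between two stopping times have conditional expectations which are $o(1)$ in $L^1$, uniformly in the stopping times. In particular,
\[
\E(W_{\tau'}-W_\tau)^2=\tfrac{16}3\,\E(\tau'-\tau)+o(1).
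\]
So the stopped processes are tight by Aldous' criterion. Every limit is a continuous martingale with quadratic variation $\frac{16}3t$ up to the stopping time. The same identity bounds the probability of stopping before a fixed time $t<N$ by $Ct/N^2+o(1)$. Letting $N\to\infty$, we conclude by L\'evy's characterisation.
\end{proof}

\subsubsection*{Step 2} \emph{The radial data converge at every $w\in\H$ which lies on none of the countably many possible discrete curves.}
\begin{proof}
Let $\tau_\epsilon$ be the first time at which $\arg(g_t(w)-W_t)$ leaves $(\epsilon,\pi-\epsilon)$. Up to this time, the radial data are continuous functionals of $g_t(w)$, $g_t'(w)$ and $W_t$. So they converge in law by Step 1. For \SLE, the times $\tau_\epsilon$ increase to the swallowing time of $w$ as $\epsilon\to0$. This time is finite, and the curve stays at positive distance from $w$. It remains to show that the discrete radial data change little after $\tau_\epsilon$, in probability, as $\delta\to0$ and then $\epsilon\to0$.

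Complete the current step and consider $\Omega_k^\delta$. By the convergence up to $\tau_\epsilon$, we may discard an event of small probability and assume that $\psi_\delta^{-1}(w)$ is at distance at least $d$ from $\partial\Omega_k^\delta$, with $d$ independent of $\epsilon$. Let $G:\Omega_k^\delta\to\D$ be conformal, sending this point to $0$ and the tip to $1$. One of the two arcs has harmonic measure at most $\epsilon$, so its image lies in $B(1,10\epsilon)$.

Fix a small $\epsilon'>0$, and let $\chi_s=G^{-1}(\D\cap\partial B(1,s))$. By the length-area estimate, there is $s\in(10\epsilon,\sqrt\epsilon)$ with $\diam\chi_s\le r(\epsilon)$, where $r(\epsilon)\to0$ as $\epsilon\to0$. By (B), curves from $\chi_s$ to $\chi_{\epsilon'}$ have diameter at least some $R(\epsilon',d)>0$. Perturb the radii so that these crosscuts avoid the vertices, and apply Proposition \ref{prop:crossing} in $\Omega^\delta_k$. Outside an event of conditional probability $C(r/R)^{\eta/4}$, the image under $G$ of the rest of the interface stays within $\epsilon'$ of $1$.

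A hull of diameter $O(\epsilon')$ changes the radial capacity and driving function by $o(1)$ as $\epsilon'\to0$. Letting $\delta\to0$, then $\epsilon\to0$, and then $\epsilon'\to0$ proves the claim.
\end{proof}

The criterion of Sheffield and Sun now gives Theorem \ref{thm:main}.\qed

\subsection{Proof of Theorem \ref{thm:converse}}
We work in the coordinate $\zeta$. After exchanging the colours if necessary, there is a small round disc $D$ with $m<0$ on $\overline D$. Mark two boundary points, and fix a point $p$ inside the white arc. Constants may now depend on these data.

Let $D'\subset D$ be a limit of Dobrushin domains. Let $h$ be any limit given by Lemma \ref{lem:limits}, and let $h^0$ be the harmonic function with the same boundary values. By \eqref{eq:continuum}, $h$ solves a linear equation $\frac12\Delta h+\mathbf b\cdot\nabla h=0$ with $|\mathbf b|\le2|m|$. It is therefore $C^1$ up to smooth parts of the white arc. When $D'=D$, the difference $h-h^0$ is superharmonic and not identically zero, so Hopf's lemma gives
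\begin{equation}\label{eq:hopf}
|\nabla h(p)|>|\nabla h^0(p)|.
\end{equation}
We show that convergence to \SLE\ would imply the opposite inequality.

Suppose that $D'$ agrees with $D$ in $B(p,2r)$ and has white boundary there. By Girsanov's theorem, $h(\zeta)=\E_\zeta[\mathcal E\,\mathbf 1_{\text{black}}]$. Here the event is that Brownian motion leaves $D'$ through the black arc, and $\mathcal E$ is the exponential martingale of $\mathbf b$ at the exit time. As $D$ is small, $\E_\zeta(\mathcal E-1)^2\le C\dist(\zeta,\partial D)$. By Cauchy-Schwarz,
\[
|h-h^0|\le C(rh^0)^{1/2}\qquad\text{on }D\cap B(p,2r).
\]
The boundary gradient estimate gives $\nabla h=O(1/r)$, and hence $\Delta(h-h^0)=O(1/r)$, on $D\cap B(p,r)$. Applying it again, we obtain on $D\cap B(p,r/2)$
\begin{equation}\label{eq:massive}
|\nabla h|^{1/2}\le|\nabla h^0|^{1/2}+Cr^{-1/4},\qquad
|\nabla h|^{1/2}\le Cr^{-1/2}\Big(\sup_{D\cap B(p,r)}h^0\Big)^{1/4}.
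\end{equation}

Assume now that the interfaces in some approximations of $D$ converge to \SLE. Write $h_t^0$ for the harmonic function of the domain slit up to time $t$. Let $\tau$ be the first time at which the curve reaches $\overline{B(p,2r)}$ or $\sup_{D\cap B(p,r)}h_t^0\le\epsilon$. For all but countably many $r$ and $\epsilon$, this time is almost surely a continuous functional of the curve, so the stopped marked domains converge in law.

Fix $\zeta\in D\cap B(p,r/2)$. By (O3) and Proposition \ref{prop:gradient}, the modulus of $\alpha F^\delta+\beta\overline{F^\delta}$ at $\zeta$ is a bounded submartingale up to $\tau$. We pass to the limit along a subsequence, using \eqref{eq:continuum} and Fatou's lemma. We apply the first bound in \eqref{eq:massive} if the curve has reached the ball, and the second otherwise. For the function $h$ of the initial domain $D$, this gives
\[
|\nabla h(\zeta)|^{1/2}\le\E\,|\nabla h^0_\tau(\zeta)|^{1/2}+Cr^{-1/4}\,\P\big[\SLE\text{ meets }\overline{B(p,2r)}\big]+Cr^{-1/2}\epsilon^{1/4}.
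\]
The probability is $O(r^{1/2})$ by the boundary estimate for SLE \cite{ak}. Let $\zeta\to p$. The process $|\nabla h^0_t(p)|^{1/2}$ is a constant multiple of $(g_t'/(g_t-W_t))^{1/2}$ evaluated at the image of $p$ on $\R$. This is a positive local martingale for \SLE, so $\E|\nabla h^0_\tau(p)|^{1/2}\le|\nabla h^0(p)|^{1/2}$. Letting $\epsilon\to0$ and then $r\to0$, we contradict \eqref{eq:hopf}.\qed

\end{document}
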